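\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vb}{\,|\,}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CKPZ}{\mathcal{C}_{\mathrm{KPZ};0}}
\newcommand{\fV}{f_{\mathsf V}}
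\newcommand{\fm}{\mathfrak{m}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\title{Limit laws and minimal shock fluctuations in KPZ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every long-time limit in law of the spatial increments of the KPZ
equation is a mixture of Brownian motions with drift. No time average is taken,
and the initial data are arbitrary and may vary with the time horizon. This
extends the classification of invariant measures, completed by Dunlap and
Sorensen, to all limit laws, time-periodic laws, and entrance laws.

We also give a sharp quantitative form of the theorem of those authors that
V-shaped solutions cannot be stationary. For every deterministic V-shaped
initial condition, the viscous shock lies in any given unit interval at time $t$
with probability $O((\log t/t)^{1/3})$. The logarithm disappears on averaging in
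time, but not otherwise: we construct a V-shaped initial condition whose shock is
tight on the scale $(t/\log t)^{1/3}$ along a sequence of times. The main tool
is a localization inequality for the continuum directed polymer that is uniform
over all initial data.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the KPZ equation on the line,
\begin{equation}\label{eq:KPZ}
\dif h=\tfrac12\big[\Delta h+(\partial_xh)^2\big]\dif t+\dif W,
\end{equation}
driven by space-time white noise. Solutions are understood in the Cole--Hopf
sense. Thus, with $Z(t,x\vb s,y)$ the fundamental solution of the stochastic
heat equation $\dif Z=\frac12\Delta Z\,\dif t+Z\,\dif W$, we set
\begin{equation}\label{eq:CH}
h(t,x)=\log\int_\RR Z(t,x\vb0,y)\,m(\dif y).
\end{equation}
Here $m(\dif y)=\e^{h(0,y)}\dif y$, or more generally $m$ is any element of the
space $\cM$ of nonexplosive initial measures (see Section~\ref{sec:spaces}).
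Random initial data are always assumed independent of the noise.

The recentered profile $\pi_0h(t,\cdot)\coloneqq h(t,\cdot)-h(t,0)$ is a Markov
process. For each $\theta\in\RR$, it preserves the law $\mu_\theta$ of a
standard two-sided Brownian motion with drift $\theta$ \cite{BG97}. It therefore
also preserves the mixtures
\[
\mu^\eta\coloneqq\int_\RR\mu_\theta\,\eta(\dif\theta),
\qquad\eta\text{ a probability measure on }\RR.
\]
Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS22} proved that an
extremal invariant measure other than the $\mu_\theta$ would have to be carried
by \emph{V-shaped} functions, meaning those with
\begin{equation}\label{eq:V}
\lim_{|x|\to\infty}f(x)/|x|=\theta\qquad\text{for some }\theta>0.
\end{equation}
The main theorem of Dunlap and Sorensen \cite[Theorem~1.1]{DS24} excludes this
possibility. Hence the $\mu^\eta$ are the only invariant measures.

This classification identifies the limit points of \emph{time-averaged} laws,
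since those are invariant. It does not identify the limit points of the laws
themselves, and it does not by itself exclude time-periodic laws. Our first
result does both. To describe the mixing measure, we use the endpoint
distribution of the continuum directed polymer,
\begin{equation}\label{eq:Q}
Q_{t,x}(\dif y)\coloneqq\e^{-h(t,x)}Z(t,x\vb0,y)\,m(\dif y),
\end{equation}
and we write $Y,Y'$ for independent samples from it.

\begin{thm}\label{thm:limits}
Let $t_n\to\infty$, and let $h_n$ solve \eqref{eq:KPZ} with arbitrary, possibly
random, initial data $m_n\in\cM$. Let $\eta_n$ be the law of $Y/t_n$ under the
averaged measure $\EE Q_{t_n,0}$ associated with $h_n$. Assume that
\begin{equation}\label{eq:tight}
\big(h_n(t_n,x)-h_n(t_n,0)\big)_n\text{ is tight for each }x\in\ZZ.
\end{equation}
Then $(\eta_n)$ is tight. Along any subsequence on which $\eta_n\to\eta$, the
law of $\pi_0h_n(t_n,\cdot)$ converges weakly to $\mu^\eta$, with respect to the
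topology of locally uniform convergence.

Condition \eqref{eq:tight} holds whenever $|h_n(0,x)|\le A_0(1+|x|)$ for all
$n$ and $x$, with a deterministic constant $A_0$.
\end{thm}

Condition \eqref{eq:tight} is necessary for a limit law to exist, so the theorem
describes all limit laws. No asymptotic slopes are assumed. In the next
statement, $(P_t)$ is the semigroup of the recentered equation on its state
space $\CKPZ$.

\begin{cor}\label{cor:entrance}
Let $\nu$ be a probability measure on $\CKPZ$. If, for arbitrarily large $t$,
there is a probability measure $\nu^{(t)}$ with $\nu^{(t)}P_t=\nu$, then
$\nu=\mu^\eta$ for some $\eta$. In particular:
\begin{enumerate}
\item If $\nu P_T=\nu$ for a single $T>0$, then $\nu=\mu^\eta$ for some $\eta$.
\item If $(\nu_t)_{t\in\RR}$ satisfies $\nu_sP_{t-s}=\nu_t$ for all $s<t$, then
there is an $\eta$ such that $\nu_t=\mu^\eta$ for all $t$.
\end{enumerate}
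\end{cor}

The case of invariant $\nu$ recovers \cite[Theorem~1.1 and Corollary~1.2]{DS24}.
Our proof uses neither those results nor the reduction to V-shaped measures in
\cite{JRS22}. It does use the Busemann limits of \cite{JRS22} in fixed
directions.

\subsection{The location of the shock}

Fix $\theta>0$, and let $\cX(\theta)$ be the set of pairs $(f_-,f_+)$ of
continuous functions such that $f_\pm(x)/x\to\pm\theta$ as $|x|\to\infty$ and
$f_+-f_-$ is strictly increasing. Every continuous function $\fV$ satisfying
\eqref{eq:V} can be written as
\begin{equation}\label{eq:fV}
\fV=\log\tfrac12\big(\e^{f_-}+\e^{f_+}\big),\qquad(f_-,f_+)\in\cX(\theta),
\end{equation}
and the dynamics preserves both $\cX(\theta)$ and the relation \eqref{eq:fV}
\cite[Lemma~4.1 and Propositions~2.2--2.3]{DS24}. Let $h_\pm$ be the solutions
started from $f_\pm$ and driven by the same noise. Following \cite{DR20,DS24},
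the \emph{shock location} $b_t$ is the unique solution of
\[
h_-(t,b_t)=h_+(t,b_t).
\]

The obstruction to stationarity found in \cite{DS24} is that $b_t$ is not tight.
Its fluctuations are computed in \cite[Theorem~1.9]{DS24} for three initial
conditions. They have order $t^{1/2}$ for two stationary choices, and order
$t^{1/3}$ for the flat choice $f_\pm(x)=\pm\theta x$. We bound them from below
for every initial condition. Put
\[
\chi(t)\coloneqq\sup_{a\in\RR}\PP(a<b_t\le a+1)
\qquad\text{and}\qquad
\sigma_t\coloneqq(t/\log t)^{1/3}.
\]

\begin{thm}\label{thm:shock}
For each $\theta>0$ there is a constant $C_\theta<\infty$ such that, for every
deterministic $(f_-,f_+)\in\cX(\theta)$,
\begin{equation}\label{eq:alltimes}
\limsup_{t\to\infty}\sigma_t\,\chi(t)\le C_\theta
\end{equation}
and
\begin{equation}\label{eq:averaged}
\limsup_{T\to\infty}T^{1/3}\cdot\frac1T\int_T^{2T}\chi(t)\,\dif t\le C_\theta.
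\end{equation}
\end{thm}

For flat data $t^{-1/3}b_t$ is tight, so $\chi(t)\ge ct^{-1/3}$ for large $t$
and the order in \eqref{eq:averaged} is optimal. One might expect the logarithm
in \eqref{eq:alltimes} to be an artifact of the proof. In fact, at exceptional
times the shock can be concentrated below the KPZ scale $t^{1/3}$.

\begin{thm}\label{thm:sharp}
For each $\theta>0$ there is an even Lipschitz function $g$, with $g(x)=o(|x|)$,
such that for $f_\pm(x)=\pm\theta x+g(x)$ and $t_n=4^n$ the sequence
$(b_{t_n}/\sigma_{t_n})_{n\ge1}$ is tight. In particular,
$\limsup_{t\to\infty}\sigma_t\chi(t)>0$.
\end{thm}

\begin{rem}
For random data in $\cX(\theta)$, conditioning on the data and applying Fatou's
lemma to \eqref{eq:alltimes} gives
$\limsup_{t\to\infty}\sup_a\PP(|b_t-a|\le\eps\sigma_t)\le2C_\theta\eps$ for all
$\eps>0$.
\end{rem}

\subsection{V-shaped solutions without time averaging}

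By \cite[Theorem~1.6]{DS24}, the limit points of the time-averaged laws of a
recentered V-shaped solution are mixtures of $\mu_{-\theta}$ and $\mu_\theta$.
We can remove the average and identify the weights.

\begin{cor}\label{cor:V}
Let $h_{\mathsf V}$ solve \eqref{eq:KPZ} with the deterministic initial
condition \eqref{eq:fV}, and let $\zeta_t=\PP(b_t\le0)$. For every bounded
continuous function $F$ on $\CKPZ$,
\[
\lim_{t\to\infty}\Big|\EE F\big(\pi_0h_{\mathsf V}(t,\cdot)\big)
-(1-\zeta_t)\int F\,\dif\mu_{-\theta}-\zeta_t\int F\,\dif\mu_\theta\Big|=0.
\]
\end{cor}

\subsection{Uniform localization of the polymer}

A shock is near $(t,x)$ when $Q_{t,x}$ gives comparable weights to two distant
regions. Theorems~\ref{thm:limits} and~\ref{thm:shock} rest on the fact that no
choice of initial data makes this likely.

\begin{thm}\label{thm:loc}
There is a universal constant $C<\infty$ with the following property. Let
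$t\ge1$ and $x\in\RR$, let $I$ be a bounded interval, and set
$\ell=\log(\e+|I|t^{-2/3})$. For every initial condition in $\cM$,
\[
\EE\,Q_{t,x}^{\otimes2}\big(Y\in I,\ |Y-Y'|\ge t^{2/3}\ell^{1/3}\big)
\le C(\ell/t)^{1/3}.
\]
\end{thm}

The idea is to add a bump to the curve $y\mapsto\log Z(t,x\vb0,y)$ around the
sampled point $Y$. This curve is the top line of the KPZ line ensemble, and
raising it costs no more than raising a Brownian bridge. If much of the polymer
measure lay far from $Y$, the bump would increase the weight of $Y$ by more than
this small cost permits.

\subsection{Comparison with previous work}

For one-dimensional particle systems with bounded rates and finite range,
Mountford \cite{Mou95} and Ram\'irez and Varadhan \cite{RV96} showed that all
limit points of the law are invariant. Theorem~\ref{thm:limits} contains the
counterpart of this statement for the KPZ equation, with a different proof.
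Convergence to a single $\mu_\theta$ under slope conditions that exclude
\eqref{eq:V} is proved in \cite{JRS22}. For the KPZ fixed point, the invariant
measures are classified in \cite{DS25}, which also finds the shock fluctuations
for three initial conditions. Eternal solutions of the fixed point are described
pathwise in \cite{BBS26,RS26}.

For exclusion processes, shock fluctuations of order $t^{1/2}$ for product
initial data go back to \cite{FF94}. Fluctuations of order $t^{1/3}$ are
obtained in \cite{FN13,FGN19,FN23}, for particular data or under scaling
assumptions. We know of no earlier bound of optimal order for all V-shaped data,
and of no earlier appearance of the scale $(t/\log t)^{1/3}$ for a shock.

Several of our tools are borrowed. The Gibbs property is due to Corwin and
Hammond \cite{CH16}. Gibbs resampling has been used to show that distant
near-maximizers (``twin peaks'') are rare in zero-temperature models
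\cite{CHH19,GH20,CHHM21}, and Theorem~\ref{thm:loc} is an estimate of that kind.
Das and Zhu \cite{DZ22} proved a much finer localization, on scale one, for the
point-to-point and point-to-line polymers. What we need instead is uniformity in
the data. Comparison with stationary solutions of nearby slopes is standard
\cite{Pim17,JRS22}, as is the use of shear invariance to relate spatial
derivatives to the polymer endpoint \cite{GK23}. The proof of
Theorem~\ref{thm:sharp} combines the argument of Dekking and Host \cite{DH91}
with the idea, used in \cite[Section~3.3]{DS24}, that polymers leaving in
opposite directions see independent halves of the noise.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the results we quote.
Theorem~\ref{thm:loc} is proved in Section~\ref{sec:loc}, and
Theorem~\ref{thm:limits} and Corollary~\ref{cor:entrance} in
Section~\ref{sec:limits}. Section~\ref{sec:shock} treats the shock and proves
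Theorems~\ref{thm:shock} and~\ref{thm:sharp} and Corollary~\ref{cor:V}. A
decoupling estimate needed only for Theorem~\ref{thm:sharp} is deferred to
Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and function spaces}\label{sec:spaces}

The heat kernel is $G(t,x)=(2\pi t)^{-1/2}\e^{-x^2/(2t)}$. We abbreviate
$\rho[F]=\int F\,\dif\rho$ and $\osc_If=\sup_If-\inf_If$. The norm of $L^p(\PP)$
is $\|\cdot\|_p$. Constants $c,C\in(0,\infty)$ may change from line to line.

As in \cite{AJRS22,JRS22}, $\cM$ consists of the nonzero positive Borel measures
$m$ on $\RR$ with $\int\e^{-ay^2}m(\dif y)<\infty$ for all $a>0$. The Polish
space $\CKPZ$ consists of the continuous $f$ with $f(0)=0$ and
$\e^{f(y)}\dif y\in\cM$. Convergence in $\CKPZ$ means locally uniform
convergence together with convergence of the integrals
$\int\e^{f(y)-ay^2}\dif y$.

\subsection{The fundamental solution}

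The field $Z$ is continuous and positive, satisfies the Chapman--Kolmogorov
equation, and $Z(t,\cdot\vb s,\cdot)$ depends only on the noise between times
$s$ and $t$ \cite{AJRS22}. By \cite[Theorem~2.17]{AJRS22}, almost surely
\begin{equation}\label{eq:TP}
y\mapsto\frac{Z(t,x'\vb s,y)}{Z(t,x\vb s,y)}\text{ is increasing whenever }
x<x'\text{ and }s<t.
\end{equation}
In particular, $Q_{t,x}$ is stochastically increasing in $x$. Define
\[
H_t(x,y)\coloneqq\log\frac{Z(t,x\vb0,y)}{G(t,x-y)}+\frac t{24},
\qquad H_t(y)\coloneqq H_t(0,y).
\]
The shift, reflection, and shear symmetries \cite[Lemma~3.1]{AJRS22} show that
$H_t(\cdot)$ is a stationary process and that, for fixed $x$ and $y$,
\begin{equation}\label{eq:sym}
H_t(x,\cdot)\overset{\mathrm{law}}=H_t(\cdot,y)\overset{\mathrm{law}}=H_t(\cdot).
\end{equation}
For a finite nonzero measure $\gamma$, let $Q^\gamma$ be the random probability
measure proportional to $\e^{H_t(y)}\gamma(\dif y)$. It is well defined because
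$\EE\e^{H_t(y)}=\e^{t/24}$. By \eqref{eq:sym}, for deterministic $m$,
\begin{equation}\label{eq:Qgamma}
Q_{t,x}\overset{\mathrm{law}}=Q^\gamma
\qquad\text{with }\gamma(\dif y)=G(t,x-y)\,m(\dif y).
\end{equation}

\begin{prop}[{\cite[Theorem~2.15]{CH16}}]\label{prop:Gibbs}
Fix $t>0$. The process $L(y)=\log Z(t,y\vb0,0)$ can be coupled with a continuous
process $L_2$ so that the following holds for all $a<b$. Given $L_2$ and the
values of $L$ outside $(a,b)$, the law of $L|_{[a,b]}$ has density proportional
to $\exp\{-\int_a^b\e^{L_2(y)-L(y)}\dif y\}$ with respect to the standard
Brownian bridge from $L(a)$ to $L(b)$.
\end{prop}

\begin{prop}[{\cite{CG20a,CG20b}, \cite[Theorem~1.3]{CGH21}}]\label{prop:tails}
There are universal constants $c,C$ such that, for $t\ge1$, $u\ge0$, and
$0<r\le t^{2/3}$,
\[
\PP\big(|H_t(0)|\ge ut^{1/3}\big)\le C\e^{-cu^{3/2}}
\qquad\text{and}\qquad
\PP\big(\osc_{[0,r]}H_t\ge ur^{1/2}\big)\le C\e^{-cu^{3/2}}.
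\]
\end{prop}

Let $\cG_t$ be the set of continuous functions $H$ such that
$|H(y)|\le t^{1/2}+|y|^{1/2}$ for all $y$. For $y_0\in\RR$ and $\delta>0$, set
\[
\Gamma_t(y_0,\delta)\coloneqq
\sup_{y\in\RR}\big[t^{-1/3}|H_t(y)|-\delta t^{-2/3}|y-y_0|\big]\ge0.
\]

\begin{lem}\label{lem:sup}
For all $t\ge1$, bounded intervals $I$, $y_0\in\RR$, and $\delta>0$,
\begin{align}
\EE\sup_I|H_t|&\le Ct^{1/3}\log^{2/3}(\e+|I|t^{-2/3}),\label{eq:supI}\\
\EE\,\Gamma_t(y_0,\delta)&\le C_\delta,\label{eq:Gamma}\\
\PP(H_t\notin\cG_t)&\le C\e^{-ct^{1/4}}.\label{eq:good}
\end{align}
\end{lem}

\begin{proof}
By Proposition~\ref{prop:tails} and stationarity, the supremum of
$t^{-1/3}|H_t|$ over any block of length $t^{2/3}$ exceeds $u$ with probability
at most $C\e^{-cu^{3/2}}$. A union bound over the blocks covering $I$ gives
\eqref{eq:supI}. For \eqref{eq:Gamma}, use the level $u+\delta j$ on the two
blocks at distance $jt^{2/3}$ from $y_0$, and sum over $j\ge0$. For
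\eqref{eq:good}, do the same with $y_0=0$ and the level $t^{1/6}+j^{1/2}$.
\end{proof}

\subsection{Busemann limits}

We need the point-to-point Busemann limit in a fixed direction.

\begin{prop}[{\cite[Sections~3 and~7]{JRS22}}]\label{prop:Bus}
For each $v\in\RR$ there is a continuous random function $\cB^v$ on $\RR^2$ such
that, almost surely,
\[
\lim_{t\to\infty}\log\frac{Z(s,x\vb-t,vt)}{Z(0,0\vb-t,vt)}=\cB^v(s,x)
\]
locally uniformly in $(s,x)$. The law of $\cB^v(0,\cdot)$ is $\mu_v$.
\end{prop}

\section{Localization of the polymer endpoint}\label{sec:loc}

We begin with a one-sided substitute for the Cameron--Martin formula.

\begin{lem}\label{lem:CM}
Let $\varphi\ge0$ be a compactly supported $\cC^2$ function, and put
\[
S_\varphi\coloneqq\frac1t\int\varphi-\int\varphi''H_t.
\]
For every measurable $F\colon\cC(\RR)\to[0,\infty]$,
\[
\EE\Big[F(H_t+\varphi)\exp\Big\{-S_\varphi-\frac12\int(\varphi')^2\Big\}\Big]
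\le\EE F(H_t).
\]
\end{lem}

\begin{proof}
By \eqref{eq:sym} we may take $H_t(y)=L(y)+y^2/(2t)+\text{const}$, with $L$ as in
Proposition~\ref{prop:Gibbs}. Then $S_\varphi=-\int\varphi''L$, and we may regard
$F$ as a function of $L$. Choose $[a,b]$ containing the support of $\varphi$, and
condition on $L_2$ and on $L$ outside $(a,b)$. Let $\mathbf E$ denote expectation
for the Brownian bridge, and let $\mathcal W(L)=\exp\{-\int_a^b\e^{L_2-L}\}$. The
Cameron--Martin formula gives
\[
\mathbf E[F(L)\mathcal W(L)]
=\mathbf E\Big[F(L+\varphi)\,\mathcal W(L+\varphi)
\exp\Big\{\int\varphi''L-\frac12\int(\varphi')^2\Big\}\Big].
\]
Since $\varphi\ge0$, we have $\mathcal W(L+\varphi)\ge\mathcal W(L)$. Insert this
bound, divide by $\mathbf E[\mathcal W(L)]$, and average over the conditioning.
\end{proof}

\begin{prop}\label{prop:loc}
Let $t\ge1$ and $w>0$, let $I$ be a bounded interval, and let $Q=Q^\gamma$ for a
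finite nonzero measure $\gamma$. Then, with a universal constant $C$,
\begin{equation}\label{eq:loc}
\EE\,Q^{\otimes2}(Y\in I,\ |Y-Y'|\ge w)
\le\frac{Cw}t+\frac Cw\Big(1+\EE\,Q\Big[\one_I(Y)\sup_{|y-Y|\le w}|H_t(y)|\Big]\Big).
\end{equation}
\end{prop}

\begin{proof}
Fix a $\cC^2$ function $\psi\colon\RR\to[0,1]$ supported in $[-1,1]$ with
$\psi(0)=1$. Set $\varphi_z(y)=\psi((y-z)/w)$ and $S(z)=S_{\varphi_z}$. Then
$\frac12\int(\varphi_z')^2=C_0/w$ for a constant $C_0$, and
\begin{equation}\label{eq:S}
|S(z)|\le\frac{Cw}t+\frac Cw\sup_{|y-z|\le w}|H_t(y)|.
\end{equation}
Let $F_z(H)=\e^{H(z)}/\int\e^H\dif\gamma$, so that $z\mapsto F_z(H_t)$ is the
density of $Q$ with respect to $\gamma$. Because $\varphi_z(z)=1$, we have
$F_z(H_t+\varphi_z)=F_z(H_t)\e^{N(z)}$, where
\begin{equation}\label{eq:N}
N(z)\coloneqq-\log Q[\e^{\varphi_z-1}]\ge Q[1-\e^{\varphi_z-1}]
\ge(1-\e^{-1})\,Q(|Y'-z|\ge w).
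\end{equation}
Apply Lemma~\ref{lem:CM} to $F_z$ and $\varphi_z$, and integrate over $z\in I$
against $\gamma$. This yields
\[
\EE\,Q\big[\one_I(Y)\exp\{N(Y)-S(Y)-C_0/w\}\big]\le\EE\,Q(I).
\]
The exponent is integrable on $\{Y\in I\}$, by \eqref{eq:S}, \eqref{eq:supI}, and
the bound $0\le N\le1$. Using $\e^u\ge1+u$, we obtain
\[
\EE\,Q[\one_I(Y)N(Y)]\le\EE\,Q[\one_I(Y)S(Y)]+C_0/w.
\]
Now \eqref{eq:loc} follows from \eqref{eq:S} and \eqref{eq:N}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
After conditioning on the data, use \eqref{eq:Qgamma} and apply
Proposition~\ref{prop:loc} with $w=t^{2/3}\ell^{1/3}$. By \eqref{eq:supI} for the
$w$-neighborhood of $I$, the expectation on the right side of \eqref{eq:loc} is at
most $Ct^{1/3}\ell^{2/3}$. Both $w/t$ and $t^{1/3}\ell^{2/3}/w$ equal
$(\ell/t)^{1/3}$.
\end{proof}

We record a variant without a logarithm. Take $w=t^{2/3}$ and any $y_0\in\RR$.
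The supremum in \eqref{eq:loc} is then at most
$t^{1/3}(\Gamma_t(y_0,1)+1+t^{-2/3}|Y-y_0|)$, so \eqref{eq:Gamma} gives
\begin{equation}\label{eq:locweighted}
\EE\,Q^{\otimes2}\big(Y\in I,\ |Y-Y'|\ge t^{2/3}\big)
\le Ct^{-1/3}\Big(1+t^{-2/3}\,\EE\,Q\big[\one_I(Y)|Y-y_0|\big]\Big).
\end{equation}

\section{Limit laws for arbitrary initial data}\label{sec:limits}

In this section we shift time, so that $h_n$ starts from $m_n$ at time $-t_n$ and
is observed at time $0$. We write
\[
X_n=\pi_0h_n(0,\cdot),\qquad Z_n(s,x;v)=Z(s,x\vb-t_n,vt_n),\qquad
r_n^v(x)=\log\frac{Z_n(0,x;v)}{Z_n(0,0;v)}.
\]
Let $\rho_n^{s,x}$ be the law of $v=Y/t_n$ under the probability measure
proportional to $Z(s,x\vb-t_n,y)\,m_n(\dif y)$, and let $\rho_n=\rho_n^{0,0}$. Then
$\eta_n=\EE\rho_n$ and
\begin{equation}\label{eq:Xrep}
\e^{X_n(x)}=\int\e^{r_n^v(x)}\rho_n(\dif v).
\end{equation}
Fix an integer $k\ge1$, write $\|\cdot\|$ for the norm of $\cC([-k,k])$, and fix a
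$1$-Lipschitz function $F\colon\cC([-k,k])\to[-1,1]$. Our goal is to prove
\begin{equation}\label{eq:goal}
\lim_{n\to\infty}\big|\EE F(X_n)-\mu^{\eta_n}[F]\big|=0.
\end{equation}

\subsection{Bounded slopes}

\begin{prop}\label{prop:bounded}
If there is a constant $A$ such that each $m_n$ is supported in $[-At_n,At_n]$,
then \eqref{eq:goal} holds.
\end{prop}

\begin{proof}
We may assume that the $m_n$ are deterministic. Indeed, convergence along every
deterministic sequence is convergence uniformly in the data, and the random case
then follows by conditioning. Fix $\eps,s>0$.

\step1 We show that the polymer selects a single slope, and that this slope is
determined before time $-s$. Let $\Lambda_n$ be the smallest median of
$\rho_n^{-s,0}$, rounded down to $\eps\ZZ$. It takes values in the finite set
$\mathcal E=\eps\ZZ\cap[-A-\eps,A]$. It is measurable with respect to the
$\sigma$-algebra $\cF_{-s}$ generated by the noise before time $-s$. If
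$|v-\Lambda_n|>2\eps$, then at least half of the mass of $\rho_n^{-s,0}$ lies at
distance at least $\eps$ from $v$. Hence
\begin{equation}\label{eq:median}
\EE\rho_n^{-s,0}(|v-\Lambda_n|>2\eps)
\le2\,\EE(\rho_n^{-s,0})^{\otimes2}(|v-v'|\ge\eps)\longrightarrow0,
\end{equation}
by Theorem~\ref{thm:loc} with $t=t_n-s$ and $I=[-At_n,At_n]$.

The density of $\rho_n$ with respect to $\rho_n^{-s,0}$ is proportional to
\[
K_n(v)\coloneqq\frac{Z_n(0,0;v)}{Z_n(-s,0;v)}
=\int_\RR Z(0,0\vb-s,z)\frac{Z_n(-s,z;v)}{Z_n(-s,0;v)}\,\dif z.
\]
By \eqref{eq:TP}, the integrand increases in $v$ for $z>0$ and decreases in $v$
for $z<0$. So, for $|v|\le A$,
\[
\int_0^1Z(0,0\vb-s,z)\frac{Z_n(-s,z;-A)}{Z_n(-s,0;-A)}\,\dif z
\le K_n(v)\le K_n(A)+K_n(-A).
\]
By Proposition~\ref{prop:Bus}, both bounds converge almost surely to limits in
$(0,\infty)$. Thus the densities $\dif\rho_n/\dif\rho_n^{-s,0}$ are bounded,
uniformly in large $n$, by a finite random variable. With \eqref{eq:median}, this
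shows that
\begin{equation}\label{eq:select}
\rho_n(|v-\Lambda_n|>2\eps)\longrightarrow0\qquad\text{in probability.}
\end{equation}

\step2 We compare $X_n$ with a Busemann function. Abbreviate
$\cB^v=\cB^v(0,\cdot)$. By \eqref{eq:TP}, if $v<v'$ then $r_n^{v'}-r_n^v$ is
increasing, and it vanishes at $0$. Therefore, for $|v-\lambda|\le2\eps$,
\[
\|r_n^v-r_n^\lambda\|
\le\big[r_n^{\lambda+2\eps}-r_n^{\lambda-2\eps}\big]_{x=-k}^{x=k}
\xrightarrow[n\to\infty]{\text{a.s.}}
\Delta^\lambda\coloneqq
\big[\cB^{\lambda+2\eps}-\cB^{\lambda-2\eps}\big]_{x=-k}^{x=k}.
\]
Since $\cB^v\sim\mu_v$, we have $\EE\Delta^\lambda=8k\eps$. The same monotonicity
gives $\sup_{|v|\le A}\|r_n^v\|\le\|r_n^A\|+\|r_n^{-A}\|$, which is almost surely
bounded in $n$. Split the integral in \eqref{eq:Xrep} according to whether
$|v-\Lambda_n|\le2\eps$. Using \eqref{eq:select} and the finiteness of
$\mathcal E$, we find that
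\begin{equation}\label{eq:sandwich}
\big(\|X_n-\cB^{\Lambda_n}\|-\Delta^{\Lambda_n}\big)_+\longrightarrow0
\qquad\text{in probability.}
\end{equation}

\step3 We decouple the slope from the Busemann functions. Put
\[
\delta(s)=\sum_{\lambda\in\mathcal E}
\Big(\big\|\EE[F(\cB^\lambda)\mid\cF_{-s}]-\mu_\lambda[F]\big\|_1
+\big\|\EE[\Delta^\lambda\mid\cF_{-s}]-8k\eps\big\|_1\Big).
\]
This quantity does not depend on $n$. It tends to $0$ as $s\to\infty$, by
backward martingale convergence and Kolmogorov's zero--one law. Since $\Lambda_n$
is $\cF_{-s}$-measurable,
\[
\big|\EE F(\cB^{\Lambda_n})-\EE\mu_{\Lambda_n}[F]\big|+\EE\Delta^{\Lambda_n}
\le8k\eps+\delta(s).
\]
The map $v\mapsto\mu_v[F]$ is bounded and $k$-Lipschitz, so \eqref{eq:select} gives
$|\EE\mu_{\Lambda_n}[F]-\mu^{\eta_n}[F]|\le2k\eps+o(1)$. Combining these bounds
with \eqref{eq:sandwich}, we get
\[
\limsup_{n\to\infty}\big|\EE F(X_n)-\mu^{\eta_n}[F]\big|\le10k\eps+\delta(s).
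\]
Let $s\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
We first show that either \eqref{eq:tight} or the linear growth bound implies
\begin{equation}\label{eq:slopestight}
\lim_{A\to\infty}\limsup_{n\to\infty}\EE\rho_n^{0,x}(|v|>A)=0
\qquad\text{for each }x\in\ZZ.
\end{equation}
By \eqref{eq:TP}, for either choice of sign,
\[
\e^{X_n(x\pm1)-X_n(x)}
\ge\rho_n^{0,x}(\pm v>A)\exp\big\{r_n^{\pm A}(x\pm1)-r_n^{\pm A}(x)\big\}.
\]
The exponent on the right converges to a Gaussian variable with mean $A$ and
variance $1$. Under \eqref{eq:tight} the left side is tight, and
\eqref{eq:slopestight} follows. Under the growth bound we use \eqref{eq:Qgamma}
instead, conditionally on the data. On the event $\{H_{t_n}\in\cG_{t_n}\}$, the
density of $v$ is proportional to $\exp\{-t_nv^2/2+R(v)\}$, where
$|R(v)|\le A_1t_n(1+|v|)$ and $A_1$ depends only on $A_0$ and $x$. If $A$ is large
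in terms of $A_1$, the mass of $\{|v|>A\}$ is exponentially small in $t_n$. So
\eqref{eq:slopestight} follows from \eqref{eq:good}.

Taking $x=0$ in \eqref{eq:slopestight} shows that $(\eta_n)$ is tight. Next, let
$\tilde m_n$ be the restriction of $m_n$ to $[-At_n,At_n]$, or $\delta_0$ if that
restriction vanishes. Define $\tilde X_n$ and $\tilde\rho_n$ from $\tilde m_n$. By
stochastic monotonicity in $x$,
\[
\sup_{|x|\le k}\rho_n^{0,x}(|v|>A)
\le\omega_n\coloneqq\rho_n^{0,k}(v>A)+\rho_n^{0,-k}(v<-A).
\]
Suppose that $\omega_n<1/2$. Then the truncation lowers $h_n(0,x)$ by an amount in
$[0,2\omega_n]$ for every $|x|\le k$. Moreover, $\tilde\rho_n$ is $\rho_n$
conditioned on a set of mass at least $1-\omega_n$. Since $|F|\le1$, it follows,
whatever the value of $\omega_n$, that
\[
|F(X_n)-F(\tilde X_n)|\le4\omega_n
\qquad\text{and}\qquad
\big|\mu^{\rho_n}[F]-\mu^{\tilde\rho_n}[F]\big|\le4\omega_n.
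\]
Proposition~\ref{prop:bounded} applies to $\tilde m_n$, so
\[
\limsup_{n\to\infty}\big|\EE F(X_n)-\mu^{\eta_n}[F]\big|
\le8\limsup_{n\to\infty}\EE\omega_n.
\]
Letting $A\to\infty$ and using \eqref{eq:slopestight} proves \eqref{eq:goal}.

Along a subsequence on which $\eta_n\to\eta$, we conclude that
$\EE F(X_n)\to\mu^\eta[F]$ for all $k$ and $F$ as above. This is the asserted weak
convergence. In particular, the laws of the $X_n$ are relatively compact, so the
growth bound implies \eqref{eq:tight}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entrance}]
Choose $t_n\to\infty$ and $h_n(0,\cdot)\sim\nu^{(t_n)}$, in the original time
coordinates. Every $\pi_0h_n(t_n,\cdot)$ has law $\nu$, so \eqref{eq:tight} holds
and Theorem~\ref{thm:limits} gives $\nu=\mu^\eta$. For part~1, take
$\nu^{(nT)}=\nu$. In part~2, each $\nu_s$ is a mixture, and hence invariant. Thus
$\nu_t=\nu_sP_{t-s}=\nu_s$ for $t>s$.
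\end{proof}

\section{Fluctuations of the shock}\label{sec:shock}

In this section constants may depend on $\theta$, but not otherwise on
$(f_-,f_+)\in\cX(\theta)$. How large $t$ must be may depend on $(f_-,f_+)$.

\subsection{Reduction to a single curve}

For a function $H$ such that the integrals converge, let $q^\pm_{t,x,H}$ be the
probability measure proportional to $\e^{H(y)+f_\pm(y)}G(t,x-y)\,\dif y$, and set
\[
D(t,x,H)\coloneqq\log\frac{\int\e^{H(y)+f_+(y)}G(t,x-y)\,\dif y}
{\int\e^{H(y)+f_-(y)}G(t,x-y)\,\dif y}.
\]
The function $(h_+-h_-)(t,x)=D(t,x,H_t(x,\cdot))$ is strictly increasing in $x$
and vanishes at $b_t$. By \eqref{eq:sym}, therefore,
\begin{equation}\label{eq:cdf}
\PP(b_t\le x)=\PP\big(D(t,x,H_t)\ge0\big)\qquad\text{for all }x\in\RR.
\end{equation}
The advantage of the right side is that one curve $H_t$ serves for every $x$. The
dependence on $x$ is then controlled by a deterministic lemma.

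\begin{lem}\label{lem:Laplace}
Let $V=(Y-x)/t$. As $t\to\infty$,
\begin{equation}\label{eq:Laplace}
\sup_{H\in\cG_t}\ \sup_{|x|\le\theta t}q^\pm_{t,x,H}\big[(V\mp\theta)^2\big]
\longrightarrow0.
\end{equation}
There is a $\cC^1$ function $t\mapsto\beta_t$, defined for large $t$, such that
$\beta_t'\to0$ and the following holds. For all large $t$, all $H\in\cG_t$, and all
$|x|\le\theta t$,
\begin{equation}\label{eq:Dprops}
\theta\le\partial_xD(t,x,H)\le3\theta
\qquad\text{and}\qquad
\pm D(t,\beta_t\pm t^{3/5},H)>0.
\end{equation}
\end{lem}

\begin{proof}
Complete the square and use $f_\pm(y)=\pm\theta y+o(|y|)$. The density of
$u=V\mp\theta$ under $q^\pm_{t,x,H}$ is then proportional to
$\exp\{-tu^2/2+R(u)\}$, where $|R(u)|\le o(t)(1+|u|)$ uniformly in $H$ and $x$. The
integral of this function is at least $\e^{-o(t)}$. For fixed $\alpha>0$ and large
$t$, its integral against $u^2\one\{|u|>\alpha\}$ is at most $\e^{-t\alpha^2/3}$.
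This proves \eqref{eq:Laplace}.

Differentiating, we find that, uniformly in $H\in\cG_t$ and $|x|\le\theta t$,
\[
\partial_xD(t,x,H)=q^+[V]-q^-[V]\to2\theta,\qquad
\partial_tD(t,x,0)=\tfrac12\big(q^+[V^2]-q^-[V^2]\big)\to0.
\]
This gives the first part of \eqref{eq:Dprops}, and also $D(t,0,0)=o(t)$. So for
large $t$ the function $D(t,\cdot,0)$ has a unique zero $\beta_t$ in
$[-\theta t,\theta t]$, and $\beta_t=o(t)$. By the implicit function theorem,
$\beta_t'=-\partial_tD/\partial_xD\to0$. Finally, for $\alpha\in[0,1]$ we have
$\alpha H\in\cG_t$, so \eqref{eq:Laplace} gives
\[
|\partial_\alpha D(t,x,\alpha H)|
=\big|q^+_{t,x,\alpha H}[H]-q^-_{t,x,\alpha H}[H]\big|\le Ct^{1/2}.
\]
Hence $|D(t,\beta_t,H)|\le Ct^{1/2}$, and the second part of \eqref{eq:Dprops}
follows from the first.
\end{proof}

\subsection{The bound at all times}

Let $t$ be large and $|a|\le\theta t/8$. Let $Q^a$ be the measure $Q^\gamma$ with
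$\gamma(\dif y)=\e^{\fV(y)}G(t,a-y)\,\dif y$. By \eqref{eq:fV},
\begin{equation}\label{eq:mixture}
Q^a=p_a\,q^+_{t,a,H_t}+(1-p_a)\,q^-_{t,a,H_t},
\qquad p_a\coloneqq\big(1+\e^{-D(t,a,H_t)}\big)^{-1}.
\end{equation}
Let $I_t=[3\theta t/4,5\theta t/4]$. If $H_t\in\cG_t$, then
$q^\pm_{t,a,H_t}(\pm I_t)\ge1/2$ by \eqref{eq:Laplace}. Consequently
\begin{equation}\label{eq:pp}
\EE[p_a(1-p_a)]\le\PP(H_t\notin\cG_t)
+4\,\EE(Q^a)^{\otimes2}\big(Y\in I_t,\ |Y-Y'|\ge\theta t\big)\le C/\sigma_t,
\end{equation}
where the last step uses \eqref{eq:good}, \eqref{eq:Qgamma}, and
Theorem~\ref{thm:loc}.

\begin{proof}[Proof of \eqref{eq:alltimes}]
By \eqref{eq:cdf} and the second part of \eqref{eq:Dprops},
\begin{equation}\label{eq:far}
\PP(a<b_t\le a+1)\le\PP(H_t\notin\cG_t)\qquad\text{if }|a-\beta_t|>2t^{3/5}.
\end{equation}
For the remaining $a$ we have $|a|\le\theta t/8$. By \eqref{eq:cdf} and the first
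part of \eqref{eq:Dprops},
\begin{align}
\PP(a<b_t\le a+1)&\le\PP\big(D(t,a,H_t)<0\le D(t,a+1,H_t)\big)\notag\\
&\le\PP(H_t\notin\cG_t)+\PP\big(|D(t,a,H_t)|\le3\theta\big)\notag\\
&\le\PP(H_t\notin\cG_t)+C\,\EE[p_a(1-p_a)].\label{eq:near}
\end{align}
The result follows from \eqref{eq:good} and \eqref{eq:pp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:V}]
It suffices to consider a sequence $t_n\to\infty$ along which
$\zeta_{t_n}\to\zeta$. We have $|p_0-\one\{D(t,0,H_t)\ge0\}|\le2p_0(1-p_0)$. So
\eqref{eq:cdf} and \eqref{eq:pp} give $\EE p_0-\zeta_t\to0$. By
\eqref{eq:mixture}, \eqref{eq:Laplace}, and \eqref{eq:good}, it follows that
$\eta_n\to(1-\zeta)\delta_{-\theta}+\zeta\delta_\theta$. Since $\fV$ grows
linearly, Theorem~\ref{thm:limits} gives convergence in law to
$(1-\zeta)\mu_{-\theta}+\zeta\mu_\theta$ in the locally uniform topology. The laws
are tight in $\CKPZ$ by \cite[Theorem~1.6(1)]{DS24}, so they converge in that
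space as well.
\end{proof}

\subsection{The time-averaged bound}

The logarithm in Theorem~\ref{thm:loc} allows for many blocks of length $t^{2/3}$
competing for the endpoint. We now show that at most times only boundedly many
compete. The reason is that the favored region moves to the right as $t$
increases, and it can travel only a distance $O(T)$ during $[T,2T]$.

\begin{proof}[Proof of \eqref{eq:averaged}]
Let $T$ be large, $\tau=T^{2/3}$, and $I=[\theta T/2,3\theta T]$. For
$s\in[T-\tau,2T+\tau]$, let $\gamma_s$ be the deterministic probability measure on
$I$ with density proportional to $\e^{\fV(y)}G(s,\beta_s-y)$. Let $y(s)\in I$ be its
median, which is unique and continuous in $s$.

Fix $t\in[T,2T]$ and $a$ with $|a-\beta_t|\le2t^{3/5}$. Let $\bar Q$ be $Q^a$
conditioned on $I$, and put $y_\pm=y(t\pm\tau)$. The density of $\bar Q$ with
respect to $\gamma_{t\pm\tau}$ is proportional to $\e^{H_t-U_\pm}$, where
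$U_\pm(y_\pm)=0$ and
\[
U_\pm'(y)=\frac{y-a}t-\frac{y-\beta_{t\pm\tau}}{t\pm\tau}
=\frac{\pm\tau(y-a)+t(\beta_{t\pm\tau}-a)}{t(t\pm\tau)}.
\]
Since $\beta'_t\to0$, we have $a=o(T)$ and $\beta_{t\pm\tau}-a=o(\tau)$, uniformly
in $t$ and $a$. Hence, with $\delta=\theta/30$,
\begin{equation}\label{eq:U}
\pm U_\pm'\ge2\delta t^{-1/3}\qquad\text{on }I.
\end{equation}
In particular, $\dif\gamma_{t+\tau}/\dif\gamma_{t-\tau}\propto\e^{U_+-U_-}$ is
increasing, so $y_-\le y_+$.

Let $\Gamma=\Gamma_t(y_+,\delta)$ and $u\ge0$. By \eqref{eq:U}, for $y\in I$,
\begin{alignat*}{2}
H_t(y)-U_+(y)&\ge-t^{1/3}\Gamma&\qquad&\text{if }y\le y_+,\\
H_t(y)-U_+(y)&\le t^{1/3}\Gamma-\delta t^{-1/3}u&&\text{if }y\ge y_++u.
\end{alignat*}
As $\gamma_{t+\tau}(Y\le y_+)=1/2$, it follows that
\[
\bar Q(Y>y_++u)\le1\wedge2\exp\{2t^{1/3}\Gamma-\delta t^{-1/3}u\}.
\]
Integrating in $u$ and using \eqref{eq:Gamma}, we get
$\EE\bar Q[(Y-y_+)_+]\le C\tau$. The same argument with $U_-$ gives
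$\EE\bar Q[(y_--Y)_+]\le C\tau$. Therefore
\[
\EE\,Q^a\big[\one_I(Y)|Y-y_+|\big]\le\EE\bar Q\big[|Y-y_+|\big]\le y_+-y_-+C\tau.
\]

Note that $I_t\subset I$ and $\theta t\ge t^{2/3}$. We may thus bound the middle
expression in \eqref{eq:pp} by means of \eqref{eq:locweighted} with $y_0=y_+$.
Together with \eqref{eq:far}, \eqref{eq:near}, and \eqref{eq:good}, this yields
\[
\chi(t)\le CT^{-1/3}\Big(1+\frac{y(t+\tau)-y(t-\tau)}\tau\Big),\qquad t\in[T,2T].
\]
To conclude, observe that
\[
\int_T^{2T}[y(t+\tau)-y(t-\tau)]\,\dif t
=\int_{2T-\tau}^{2T+\tau}y(s)\,\dif s-\int_{T-\tau}^{T+\tau}y(s)\,\dif s
\le2\tau|I|=5\theta T\tau.\qedhere
\]
\end{proof}

\subsection{Initial data with minimal fluctuations}

To prove Theorem~\ref{thm:sharp}, we choose the data so as to cancel the
curvature of the heat kernel on a long interval. The height then behaves like a
maximum over polynomially many blocks, which is more concentrated than the
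contribution of a single block. For an interval $J$, set
\[
M(J)\coloneqq\log\int_J\e^{H_t(y)}\,\dif y,
\qquad\fm(\lambda)\coloneqq\EE M([-\lambda,\lambda]).
\]

\begin{prop}\label{prop:conc}
For every large $t$ there is a $\lambda\in[t^{9/10},t^{19/20}]$ such that
\[
\big\|M([-\lambda,\lambda])-\fm(\lambda)\big\|_1
+\big\|M([-2\lambda,2\lambda])-\fm(\lambda)\big\|_1\le C\sigma_t.
\]
\end{prop}

\begin{proof}
The function $\fm$ is increasing. By \eqref{eq:supI}, it is bounded in absolute
value by $Ct^{1/3}(\log t)^{2/3}$ on $[1,t]$. There are at least $c\log t$ numbers
of the form $4^jt^{9/10}$ in $[t^{9/10},t^{19/20}]$. So one of them, which we call
$\lambda$, satisfies
\begin{equation}\label{eq:pigeon}
\fm(4\lambda)-\fm(\lambda)\le Ct^{1/3}(\log t)^{-1/3}=C\sigma_t.
\end{equation}
Let $M_\pm=M(\pm[2\lambda,4\lambda])$. Each has the law of $M([-\lambda,\lambda])$,
and each is at most $M([-4\lambda,4\lambda])$. As in \cite{DH91}, we deduce that
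\[
\|M_+-M_-\|_1=2\,\EE\max\{M_+,M_-\}-2\fm(\lambda)\le C\sigma_t.
\]
By Lemma~\ref{lem:decouple} and its mirror image, there are independent random
variables $\hat M_\pm$ with mean $\fm(\lambda)$ such that
$\|\hat M_\pm-M_\pm\|_1\le Ct^{3/10}\log t=o(\sigma_t)$. Jensen's inequality gives
\[
\|\hat M_+-\fm(\lambda)\|_1\le\|\hat M_+-\hat M_-\|_1\le C\sigma_t.
\]
This bounds the first term in the statement. For the second, note that
$M([-2\lambda,2\lambda])-M([-\lambda,\lambda])$ is nonnegative and, by
\eqref{eq:pigeon}, has mean at most $C\sigma_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\lambda_n$ be given by Proposition~\ref{prop:conc} at time $t_n=4^n$, for
$n\ge n_0$. We take $n_0$ so large that $\lambda_n\le\theta t_n/4$ for all
$n\ge n_0$. Define
\[
g(y)=-\sum_{n\ge n_0}\frac1{2t_n}\Big(\lambda_n^2-(|y|-\theta t_n)^2\Big)_+.
\]
The summands have disjoint supports, and their Lipschitz constants
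$\lambda_n/t_n$ tend to $0$. So $g$ is even, Lipschitz, nonpositive, and $o(|y|)$,
and the pair $f_\pm(y)=\pm\theta y+g(y)$ lies in $\cX(\theta)$.

Fix a large $n$. Write $t=t_n$, $\lambda=\lambda_n$, and
$c_t=\theta^2t/2-\lambda^2/(2t)$. For $y=\pm\theta t+u$,
\[
f_\pm(y)-\frac{y^2}{2t}\le c_t-\frac{(u^2-\lambda^2)_+}{2t},
\qquad\text{with equality if }|u|\le\lambda.
\]
Suppose that $H_t\in\cG_t$, and consider the integral of
$\exp\{H_t(y)+f_\pm(y)-y^2/(2t)-c_t\}$. The region $|u|\le\lambda$ contributes at
least $\e^{-Ct^{1/2}}$. The region $|u|>2\lambda$ contributes at most
$\e^{-t^{4/5}}$, because there $(u^2-\lambda^2)/(2t)\ge3u^2/(8t)$ and
$\lambda^2/t\ge t^{4/5}$. Hence the logarithm of the integral lies between
\[
M(\pm\theta t+[-\lambda,\lambda])
\qquad\text{and}\qquad
M(\pm\theta t+[-2\lambda,2\lambda])+1.
\]
The difference of the two logarithms is $D(t,0,H_t)$. By stationarity and
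Proposition~\ref{prop:conc},
\[
\EE\big[|D(t,0,H_t)|\,\one\{H_t\in\cG_t\}\big]\le C\sigma_t.
\]
Fix $K>0$. For large $n$, \eqref{eq:cdf} and the bound $\partial_xD\ge\theta$ in
\eqref{eq:Dprops} give
\[
\PP(|b_t|>K\sigma_t)
\le2\,\PP(H_t\notin\cG_t)
+\PP\big(H_t\in\cG_t,\ |D(t,0,H_t)|\ge\theta K\sigma_t\big)
\le o(1)+C/K.
\]
This proves tightness. For the last assertion, take $K$ large and cover
$[-K\sigma_t,K\sigma_t]$ by unit intervals.
\end{proof}

\appendix
\section{A technical lemma}\label{sec:app}

Let $\cF^+$ be the $\sigma$-algebra generated by the noise in the half-plane
$\{x>0\}$.

\begin{lem}\label{lem:decouple}
Let $t$ be large, $\lambda\in[t^{9/10},t/4]$, and $J=[2\lambda,4\lambda]$. There is
an $\cF^+$-measurable random variable $\hat M$ with $\EE\hat M=\fm(\lambda)$ and
$\|\hat M-M(J)\|_1\le Ct^{3/10}\log t$.
\end{lem}

\begin{proof}
Put $x_0=t^{3/5}$ and
\[
M'=\log\int_J\e^{H_t(x_0,y)}\dif y,\qquad\hat M=\EE[M'\mid\cF^+].
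\]
By \eqref{eq:sym} and stationarity, $\EE\hat M=\fm(\lambda)$.

\step1 We compare $M'$ with $M(J)$. Let $d(y)=H_t(x_0,y)-H_t(0,y)$. By
\eqref{eq:TP}, the function $d(y)+x_0y/t$ is increasing. Hence
\[
|M'-M(J)|\le\sup_J|d|\le1+\max\{|d(j)|:j\in\ZZ\cap[0,t+1]\}.
\]
Since $x_0\le t^{2/3}$, Proposition~\ref{prop:tails} and \eqref{eq:sym} give
$\PP(|d(j)|\ge ux_0^{1/2})\le C\e^{-cu^{3/2}}$. A union bound yields
$\|M'-M(J)\|_1\le Ct^{3/10}\log t$. It now suffices to show that
$\|M'-\hat M\|_2\le C$.

\step2 We reduce this to a bound on the polymer density
\[
\varrho_y(s,z)\coloneqq\frac{Z(t,x_0\vb s,z)\,Z(s,z\vb0,y)}{Z(t,x_0\vb0,y)}.
\]
Let $\mathcal D$ denote the Malliavin derivative. The Gaussian Poincar\'e
inequality, applied conditionally on $\cF^+$, gives
\begin{equation}\label{eq:Poincare}
\|M'-\hat M\|_2^2
\le\int_0^t\!\int_{-\infty}^0\|\mathcal D_{s,z}M'\|_2^2\,\dif z\,\dif s.
\end{equation}
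We have $\e^{M'}=\phi(t,x_0)$, where $\phi$ solves the stochastic heat equation with
the bounded initial condition $\e^{t/24}\one_J(y)/G(t,x_0-y)$. The chaos expansion
gives the standard formula $\mathcal D_{s,z}\phi(t,x_0)=Z(t,x_0\vb s,z)\phi(s,z)$, so
\[
\mathcal D_{s,z}M'=\int_J\e^{H_t(x_0,y)-M'}\varrho_y(s,z)\,\dif y.
\]
(To justify the chain rule, apply it to $\log(\phi(t,x_0)+\eps)$ and let
$\eps\downarrow0$.) The exponent $H_t(x_0,y)-M'$ is at most the oscillation of
$H_t(x_0,\cdot)$ over a unit subinterval of $J$ containing $y$. By
Proposition~\ref{prop:tails}, the oscillation of $H_r$ over a unit interval has
exponential moments of every order, uniformly in $r\ge1$. By the inequalities of
Minkowski and H\"older,
\begin{equation}\label{eq:DM}
\|\mathcal D_{s,z}M'\|_2\le Ct\sup_{y\in J}\|\varrho_y(s,z)\|_4.
\end{equation}

\step3 Fix $y\in J$, $s\in(0,t)$, and $z<0$. Write
\[
\varsigma^2=\frac{s(t-s)}t,\qquad\bar z=\frac{sx_0+(t-s)y}t,
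\qquad\kappa=\frac{(z-\bar z)^2}{2\varsigma^2}.
\]
Factoring out the heat kernels, we have
\begin{equation}\label{eq:factor}
\varrho_y(s,z)=(2\pi\varsigma^2)^{-1/2}\,\e^{-\kappa}\,\e^{\Xi_1+\Xi_2-\Xi_3}.
\end{equation}
Here $\Xi_1$ and $\Xi_2$, as functions of $z$, have the laws of $H_{t-s}$ and $H_s$.
The variable $\Xi_3$ does not depend on $z$ and has the law of $H_t(0)$. Since
$\bar z^2\ge4\varsigma^2x_0y/t$ and $\varsigma^2\le t/4$,
\begin{equation}\label{eq:kappa}
\kappa\ge\frac{\bar z^2+z^2}{2\varsigma^2}\ge4t^{1/2}+\frac{2z^2}t.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\|\varrho_y(s,z)\|_4\le C\exp\{-c\kappa t^{-1/3}\}.
\end{equation}

Suppose first that $\varsigma\le1$. Proposition~\ref{prop:tails} gives
$\EE\e^{12|H_r(0)|}\le\e^{Cr}$ for $r\ge1$. The moment bounds for the stochastic
heat equation \cite{CD15} give $\sup_{0<r\le1}\EE\e^{12H_r(0)}<\infty$. So, by
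H\"older's inequality, $\|\varrho_y(s,z)\|_4\le\varsigma^{-1}\e^{Ct-\kappa}$. As
$\bar z\ge x_0$, we have $\kappa\ge t^{6/5}/(2\varsigma^2)$. The last bound is
therefore at most $\e^{-\kappa/2}$ for large $t$, which proves \eqref{eq:claim} in
this case.

Suppose next that $\varsigma>1$, so that $s>1$ and $t-s>1$. The function
$\varrho_y(s,\cdot)$ is a probability density, and the Gaussian factor in
\eqref{eq:factor} is increasing on $[z,z+1]$. Therefore
\[
1\ge\int_z^{z+1}\varrho_y(s,z')\,\dif z'
\ge\varrho_y(s,z)\exp\big\{-\osc_{[z,z+1]}\Xi_1-\osc_{[z,z+1]}\Xi_2\big\},
\]
and so $\|\varrho_y(s,z)\|_8\le C$. Moreover, $\varrho_y(s,z)\le\e^{-\kappa/2}$ unless
some $|\Xi_i|$ exceeds $\kappa/6$. By Proposition~\ref{prop:tails}, that event has
probability at most $C\exp\{-c\kappa t^{-1/3}\}$. The Cauchy--Schwarz inequality now
gives \eqref{eq:claim}.

Combining \eqref{eq:Poincare}, \eqref{eq:DM}, \eqref{eq:kappa}, and
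\eqref{eq:claim}, we obtain
\[
\|M'-\hat M\|_2^2
\le Ct^3\int_{-\infty}^0\exp\{-ct^{1/6}-cz^2t^{-4/3}\}\,\dif z\le C.\qedhere
\]
\end{proof}

\end{document}
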